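\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thmint}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pg}{\mathbb{P}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\m}{\mathfrak{m}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Exactness of groups of polynomial automorphisms]{Exactness and invariant fibrations for groups of polynomial automorphisms in arbitrary characteristic}
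\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14R10, 14E07, 14G17, 20F69}

\begin{document}

\begin{abstract}
Let $k$ be a field of any characteristic. We prove that the group of polynomial automorphisms of the affine three-space over $k$ is exact, so that all its countable subgroups satisfy the Novikov conjecture. In every dimension, we show that a group of polynomial automorphisms is exact as soon as the stabilizers of rational fibrations are. We also prove a Margulis lemma: if the degrees in such a group grow at an exponential rate below a constant depending only on the dimension, then they are bounded or the group preserves a fibration. The proofs combine Siu's inequality with an analogue of Minkowski's theorem for degree functions, which we obtain from the Cartier operator.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be a field and let $n\ge 2$. We denote by $\Aut(\A^n_k)$ the group of $k$-automorphisms of the ring $R=k[x_1,\dots,x_n]$, and by $\K$ the fraction field of $R$. Extending the scalars only enlarges this group, so we assume from now on that $k$ is algebraically closed. The \emph{degree} of an automorphism $g$ is $\deg(g)=\max_i\deg(gx_i)$.

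A group $\Gamma$ is \emph{exact}, or has \emph{property A}, if for every finite set $S\subset\Gamma$ and every $\epsilon>0$ there are a finite set $F\subset\Gamma$ and probability measures $\mu_g$ supported on $gF$, for $g\in\Gamma$, such that
\[
\|\mu_g-\mu_{gs}\|_1\le\epsilon\qquad (g\in\Gamma,\ s\in S).
\]
For a countable group this is equivalent to the existence of an amenable action on a compact space, and to the exactness of the reduced $C^*$-algebra (\cite{HR00,Oza00}). We prove:

\begin{thmint}\label{thm_A}
The group $\Aut(\A^3_k)$ is exact, whatever the characteristic of $k$.
\end{thmint}

By theorems of Yu \cite{Yu00} and Higson \cite{Hig00}, every countable subgroup of $\Aut(\A^3_k)$ therefore embeds coarsely in a Hilbert space, has an injective Baum--Connes assembly map, and satisfies the Novikov conjecture on higher signatures.

Linear groups over any field are exact, by Guentner, Higson and Weinberger \cite{GHW05}. Exactness was later established for mapping class groups by Hamenst\"adt \cite{Ham09} and Kida \cite{Kid08}, for outer automorphism groups of free groups by Bestvina, Guirardel and Horbez \cite{BGH22}, and for those of virtually special groups by Fioravanti \cite{Fio25}. For $\Aut(\A^2_k)$ it follows from the classical decomposition as an amalgamated product. In dimension three the affine and triangular maps no longer generate the group in characteristic zero (\cite{SU04}), and the non-positively curved space of Lamy and Przytycki \cite{LP21} is built for the tame subgroup.

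Our main concern is positive characteristic, where Kodaira vanishing fails and the boundedness of Fano varieties is not at our disposal. In this case $\Aut(\A^3_k)$ contains groups which are very far from being linear, such as the Kazhdan groups with infinitely many alternating quotients of Caprace and Kassabov \cite{CK23}.

\medskip

Most of the argument works in every dimension. By a \emph{fibration} we mean a field $k\subsetneq\K'\subsetneq\K$ which is algebraically closed in $\K$. It corresponds to a dominant rational map $\A^n\dashrightarrow B$ with irreducible general fibres and $0<\dim B<n$.

\begin{thmint}\label{thm_B}
A subgroup $\Gamma$ of $\Aut(\A^n_k)$ is exact if and only if the stabilizer in $\Gamma$ of every fibration is exact.
\end{thmint}

When $n=3$, the base and the generic fibre of a fibration have dimension at most two. We check that their groups of birational transformations are exact, and Theorem \ref{thm_A} follows. We do not prove that $\Aut(\A^n_k)$ is exact for $n\ge4$. The base may then be a non-affine variety of dimension at least three, to which our method does not apply.

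\medskip

The same tools describe the groups whose degrees grow slowly. For a finite symmetric set $S\subset\Aut(\A^n_k)$ containing the identity, put
\[
\lambda(S)=\lim_{m\to+\infty}\ \max_{g\in S^m}\deg(g)^{1/m}.
\]

\begin{thmint}\label{thm_C}
There is a constant $\rho>1$, depending only on $n$, with the following property. If $\lambda(S)<\rho$, then the group generated by $S$ has bounded degree or preserves a fibration.

In particular, if the sequence $\deg(f^m)$, $m\ge0$, of an automorphism $f$ is unbounded and grows subexponentially, then $f$ preserves a fibration.
\end{thmint}

The second assertion is the analogue of the theorem of Gizatullin, Cantat and Diller--Favre on birational maps of surfaces (\cite{Giz80,Can01,DF01}). For the complex affine plane it is contained in the work of Friedland and Milnor \cite{FM89}.

\medskip

We now describe the proofs. For $h\in\Aut(\A^n_k)$, let $\deg_h(P)=\deg(h^{-1}P)$ be the degree of $P$ in the coordinates $hx_1,\dots,hx_n$. A \emph{gauge} is a function on $R$ of the form
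\[
\delta=\max_{h\in\Sigma}\ w_h\deg_h,
\]
where $\Sigma$ is a finite non-empty set of automorphisms and the $w_h$ are positive real numbers. Two gauges $\delta,\delta'$ are \emph{$\rho$-close} if $\rho^{-1}\delta\le\delta'\le\rho\delta$. If $\lambda(S)<\rho$ and $|h|$ denotes the word length, then $\sup_h\rho^{-|h|}\deg_h$ is a gauge which is $\rho$-close to its images under $S$. This is the tempering device of Pesin theory (see \cite{BP07}). The difficulty is to extract an invariant object from an almost invariant gauge, and this is done by the next result.

\begin{thmint}\label{thm_D}
There are constants $\rho>1$ and $N$, depending only on $n$, such that one can attach to every gauge a non-empty set of \emph{markers} with the following properties.
\begin{enumerate}
\item[(i)] A marker is either a fibration, or a subspace of $R$ of dimension at most $N$ containing $n$ algebraically independent polynomials. Its \emph{colour} consists of its type together with its transcendence degree, respectively its dimension.
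\item[(ii)] The construction is equivariant under $\Aut(\A^n_k)$.
\item[(iii)] If $\delta$ and $\delta'$ are $\rho$-close, then a marker of $\delta$ and a marker of $\delta'$ with the same colour are equal.
\end{enumerate}
\end{thmint}

The fibrations come from the polynomials which vanish to high order at a generic point. In characteristic zero this construction is due to Hwang and Keum \cite{HK03}, and it rests on the differentiation lemma of Ein, K\"uchle and Lazarsfeld \cite{EKL95}, which uses generic smoothness. We differentiate instead with respect to $n$ polynomials of small gauge. These polynomials are produced by the Cartier operator, in the way that Musta\c{t}\u{a} and Schwede \cite{MS14} produce sections of adjoint line bundles. The constants are uniform because automorphisms have constant Jacobian, so that both operations look the same in all systems of coordinates.

In an arbitrary group the degrees grow exponentially, and the above supremum is infinite. To prove Theorem \ref{thm_B}, we cut the group into pieces on which all the intermediate degrees are almost constant, and we show that the growth along paths in such a piece is subexponential (Proposition \ref{prop_subexp}). This step uses Siu's inequality, following the technique for comparing degrees of Boucksom, Favre and Jonsson \cite{BFJ08} and Dang \cite{Dan20}.

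\subsection*{Organization of the paper}
Section \ref{sec_exact} contains a criterion for exactness. The estimate on degrees is proved in \S\ref{sec_degrees}, and Theorem \ref{thm_D} in \S\ref{sec_gauges}. Birational maps of surfaces are treated in \S\ref{sec_surfaces}. Theorems \ref{thm_A}, \ref{thm_B} and \ref{thm_C} are deduced in \S\ref{sec_applications}.

\section{Exact groups}\label{sec_exact}

\subsection{General facts}
A group is exact if and only if its finitely generated subgroups are exact. Exactness passes to subgroups and is stable under extensions (\cite{KW99}). Amenable groups are exact, and so is $\mathrm{GL}_m$ of any field (\cite{GHW05}). We use these facts without further comment. Symmetric subsets of a group are always assumed to contain the identity.

\subsection{A colouring criterion}
The following is a special case of the gluing theorem of Dadarlat and Guentner \cite{DG07}. We include the proof.

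\begin{prop}\label{prop_criterion}
Let $\Gamma$ act on a set $\mathcal{X}$ with exact stabilizers, and let $D$ be an integer. Suppose that for every finite symmetric set $S\subset\Gamma$ there are maps $c:\Gamma\to\{1,\dots,D\}$ and $O:\Gamma\to\mathcal X$ such that:
\begin{enumerate}
\item[(i)] $O(gs)=O(g)$ whenever $s\in S$ and $c(gs)=c(g)$;
\item[(ii)] the set $\{g^{-1}O(g)\mid g\in\Gamma\}$ is finite.
\end{enumerate}
Then $\Gamma$ is exact.
\end{prop}

\begin{proof}
Fix a finite symmetric set $S_0$, a number $\epsilon>0$ and an integer $r\ge1$. Take $c$ and $O$ for $S=S_0^{2r}$, and let $U$ range over the non-empty fibres of the map $(c,O)$. Put
\[
\chi_U(g)=\max\big(0,\,1-\dist(g,U)/r\big),\qquad \pi_U=\chi_U\Big/\sum_{U'}\chi_{U'},
\]
where $\dist$ is the distance, possibly infinite, in the graph whose edges are the pairs $(g,gs)$ with $s\in S_0$. We have $\sum_U\chi_U\ge1$. By (i), at most $D$ of the functions $\chi_U$ are non-zero at a given point. Hence $\sum_U|\pi_U(g)-\pi_U(gs)|\le4D/r$ for $s\in S_0$.

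Let $O_1,\dots,O_m$ be the elements of the set in (ii), and let $H_j$ be the stabilizer of $O_j$. Whenever $O_i$ and $O_j$ lie in the same orbit, choose $f_{ij}\in\Gamma$ with $f_{ij}O_i=O_j$. If $g_0,g\in U$, with $O(g_0)=g_0O_j$ and $O(g)=gO_i$, then $g\in g_0H_jf_{ij}$. So there is a finite set $F_0$ such that each set $US_0^r$ lies in some $g_0H_jF_0$.

Write each $g\in US_0^r$ as $g_0h(g)f$ with $h(g)\in H_j$ and $f\in F_0$. For $s\in S_0$, the elements $h(g)^{-1}h(gs)$ lie in the finite set $F_0S_0F_0^{-1}$. Since the finitely many groups $H_j$ are exact, we obtain a finite set $F$ independent of $U$, and probability measures $\mu^U_g$ on $gF$ for $g\in US_0^r$, such that $\|\mu_g^U-\mu^U_{gs}\|_1\le\epsilon$ whenever $s\in S_0$ and both are defined. The measures $\mu_g=\sum_U\pi_U(g)\mu_g^U$ then satisfy $\|\mu_g-\mu_{gs}\|_1\le\epsilon+4D/r$ for $s\in S_0$.
\end{proof}

\section{Degrees of birational maps}\label{sec_degrees}

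\subsection{Positivity}
In this section $\Gamma$ is any subgroup of the Cremona group $\Aut(\K/k)$. For $g\in\Aut(\K/k)$, let $L_g$ be the pullback of the hyperplane class by the birational map $[1:gx_1:\dots:gx_n]$, and write $L=L_1$. Finitely many such classes are always viewed as big and nef Cartier classes on a normal projective model of $\K$ on which the corresponding maps are regular. Intersection numbers do not depend on the model. The group acts on the models and preserves these numbers, and $gL_h=L_{gh}$. The \emph{intermediate degrees} of $g$ are the positive integers
\[
d_i(g)=(L_g^i\cdot L^{n-i}),\qquad 0\le i\le n.
\]
We have $d_0=d_n=1$ and $(L_h\cdot L_g^{n-1})=d_1(g^{-1}h)$. If $g$ is a polynomial automorphism, then $d_1(g)=\deg(g)$.

We write $\alpha\le\beta$ when $\beta-\alpha$ is pseudo-effective. Such an inequality may be intersected with $n-1$ nef classes. We need two classical results, valid in all characteristics.

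\begin{thm}\label{thm_siu}
Let $\alpha$ and $\beta$ be nef real classes on a projective variety of dimension $n$.
\begin{enumerate}
\item[(i)] \textup{(Siu's inequality; see \cite{Cut15,Dan20}.)} If $(\beta^n)>0$, then $\alpha\le n\dfrac{(\alpha\cdot\beta^{n-1})}{(\beta^n)}\,\beta$.
\item[(ii)] \textup{(Khovanskii--Teissier; see \cite[\S1.6]{Laz04}.)} The sequence $i\mapsto(\alpha^i\cdot\beta^{n-i})$ is log-concave.
\end{enumerate}
\end{thm}

\subsection{Paths with almost constant degrees}
Fix a finite symmetric set $S\subset\Gamma$, and join $g$ to $gs$ by an edge for each $s\in S$. Put $C=n\max_{s\in S}d_1(s)$. Siu's inequality gives $L_{gs}\le CL_g$. Hence each function $\log d_i$ varies by less than $B:=1+n\log C$ along an edge. Define
\[
c_0(g)=\big(\lfloor B^{-1}\log d_i(g)\rfloor \bmod 2\big)_{1\le i\le n-1}.
\]
This function takes at most $2^{n-1}$ values. A \emph{piece} is a connected component of the subgraph induced on a fibre of $c_0$. We endow a piece $\Lambda$ with its own path metric $\dist_\Lambda$. The integers $\lfloor B^{-1}\log d_i\rfloor$ are constant on $\Lambda$, so that
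\begin{equation}\label{eq_box}
d_i(g)\le e^Bd_i(g')\qquad(g,g'\in\Lambda,\ 0\le i\le n).
\end{equation}

\begin{prop}\label{prop_subexp}
There is a function $\varphi:\mathbb N\to[1,+\infty)$ with $\log\varphi(\ell)=o(\ell)$ such that
\[
(L_h\cdot L_g^{n-1})\le\varphi(\dist_\Lambda(g,h))
\]
for every piece $\Lambda$ and all $g,h\in\Lambda$.
\end{prop}

\begin{proof}
For $1\le i\le n$, let $\varphi_i(\ell)$ be the supremum of
\[
(L_h\cdot L_g^{i-1}\cdot L^{n-i})/d_i(g)
\]
over all pieces $\Lambda$ and all $g,h\in\Lambda$ with $\dist_\Lambda(g,h)\le\ell$. Then $1\le\varphi_i(\ell)\le C^\ell$. We show by induction on $i$ that $\log\varphi_i(\ell)=o(\ell)$. The case $i=n$ is the proposition.

Put $\psi=\max(1,\varphi_1,\dots,\varphi_{i-1})$ and fix $\ell\ge1$. Take a piece $\Lambda$ and a point $g_0\in\Lambda$, and set
\[
\tau=C^\ell e^{2B}\,\frac{d_i(g_0)}{d_{i-1}(g_0)},\qquad Y_g=L_g+\tau L\quad(g\in\Lambda).
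\]
By log-concavity and \eqref{eq_box}, for all $g\in\Lambda$ and $m\ge i$ we have
\begin{equation}\label{eq_tau}
C^\ell\, d_m(g)\le\tau\, d_{m-1}(g).
\end{equation}
Moreover $d_m(g)\tau^{n-m}\le(Y_g^n)$ for every $m$. Let $g,h\in\Lambda$ be at distance at most $\ell$, and expand
\[
(L_h\cdot Y_g^{n-1})=\sum_{m=1}^n\binom{n-1}{m-1}a_m,\qquad a_m=(L_h\cdot L_g^{m-1}\cdot L^{n-m})\,\tau^{n-m}.
\]
For $m<i$ we have $a_m\le\psi(\ell)(Y_g^n)$. For $m\ge i$, inequality \eqref{eq_tau} gives
\[
a_m\le C^\ell d_m(g)\tau^{n-m}\le d_{m-1}(g)\tau^{n-m+1}\le(Y_g^n).
\]
By Siu's inequality $L_h\le n2^{n-1}\psi(\ell)Y_g$, and therefore
\[
Y_h\le n2^n\psi(\ell)\,Y_g.
\]

Now let $\dist_\Lambda(g_0,h)\le M$. Cutting a path from $g_0$ to $h$ into segments of length at most $\ell$, we get $L_h\le(n2^n\psi(\ell))^{\lceil M/\ell\rceil}Y_{g_0}$. We intersect with $L_{g_0}^{i-1}\cdot L^{n-i}$ and use the definition of $\tau$. Since $\Lambda$, $g_0$ and $h$ were arbitrary, we obtain
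\[
\varphi_i(M)\le\big(n2^n\psi(\ell)\big)^{\lceil M/\ell\rceil}\,(1+C^\ell e^{2B}).
\]
Thus $\limsup_MM^{-1}\log\varphi_i(M)\le\ell^{-1}\log(n2^n\psi(\ell))$. By the induction hypothesis, which is empty when $i=1$, the right hand side tends to $0$ as $\ell\to+\infty$.
\end{proof}

\section{Gauges on the polynomial ring}\label{sec_gauges}

\subsection{Two filtrations}
Let $\delta=\max_{h\in\Sigma}w_h\deg_h$ be a gauge. Constants, including $0$, are given degree $0$. The values of $\delta$ form a closed discrete subset of $\mathbb R$. For $t>0$ we put
\[
V_t=V_t(\delta)=\{P\in R\mid\delta(P)\le t\}.
\]
This is a finite dimensional space, and $V_sV_t\subset V_{s+t}$. For an extension $\Omega$ of $k$, the same formula defines $\delta$ on $R_\Omega=R\otimes_k\Omega$, and the corresponding spaces are the $V_t\otimes\Omega$.

Let $\Omega$ be algebraically closed. A point $\xi\in\A^n(\Omega)$ is \emph{generic} if its coordinates are algebraically independent over $k$. Every $u\in\K$ is then regular at $\xi$. We set
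\[
\F_t(\xi)=\{F\in R_\Omega\mid F(\xi)=0,\ \ \delta(F)\le t\ord_\xi F\},
\]
and we let $Z_t(\xi)\subset\A^n_\Omega$ be the union of the irreducible components through $\xi$ of the common zero locus of $\F_t(\xi)$. If $\m$ is the ideal of $\xi$, then $\F_t(\xi)$ is the union of the linear spaces $(V_{tm}\otimes\Omega)\cap\m^m$ for $m\ge1$. So the formation of $Z_t(\xi)$ commutes with extensions and with $k$-automorphisms of $\Omega$. Any two generic points are conjugate under a $k$-automorphism of a larger algebraically closed field. It follows that the dimension of $Z_t(\xi)$, its number of components, and the field
\[
\K_t=\K_t(\delta)=\{u\in\K\mid u-u(\xi)\text{ vanishes on }Z_t(\xi)\}
\]
do not depend on $\xi$.

An element of $\K$ which is algebraic over $\K_t$ is constant on each component of $Z_t(\xi)$, so $\K_t$ is algebraically closed in $\K$. We have $\K_t=\K$ if and only if $Z_t(\xi)=\{\xi\}$. This is the case for $t\ge\max_i\delta(x_i)$. On the other hand $\ord_\xi F\le\deg_hF$ for $F\ne0$, so $\F_t(\xi)=\{0\}$ and $\K_t=k$ for $t<\max_hw_h$.

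Both families $V_t$ and $\K_t$ increase with $t$. If $\delta'\le\rho\delta$, then
\begin{equation}\label{eq_interleave}
V_t(\delta)\subset V_{\rho t}(\delta'),\qquad \K_t(\delta)\subset\K_{\rho t}(\delta').
\end{equation}
Automorphisms act on gauges by $(g\delta)(P)=\delta(g^{-1}P)$, so that $g\deg_h=\deg_{gh}$. By transport of structure, $V_t(g\delta)=gV_t(\delta)$ and $\K_t(g\delta)=g\K_t(\delta)$.

\subsection{Existence of polynomials of small gauge}
The next statement plays the role of Minkowski's theorem. The polynomials which witness the equality $\K_t=\K$ may have arbitrarily large gauge, whereas those in the conclusion do not.

\begin{prop}\label{prop_minkowski}
If $\K_t=\K$, then $V_{(n+2)t}$ contains $n$ polynomials with non-zero Jacobian.
\end{prop}

\begin{proof}
Let $\xi\in\A^n(\Omega)$ be generic, with local ring $(\mathcal O,\m)$. Choose non-zero $F_1,\dots,F_r\in\F_t(\xi)$ having $\xi$ as an isolated common zero. Replacing them by powers, we may assume that for some $m\ge1$:
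\begin{equation}\label{eq_hyp}
F_i\in\m^m,\qquad\delta(F_i)\le tm,\qquad \mathfrak a=(F_1,\dots,F_r)\mathcal O\ \text{ has finite colength.}
\end{equation}
We show that \eqref{eq_hyp} alone implies that $V_{(n+2)t}\otimes\Omega\to\mathcal O/\m^2$ is surjective. The differentials of the elements of $V_{(n+2)t}$ then span the cotangent space at $\xi$, as required.

Choose $c$ such that $V_c\otimes\Omega$ maps onto $\mathcal O/\mathfrak a$. Multiplying by monomials in the $F_i$, we see that $V_{c+jtm}\otimes\Omega$ maps onto $\mathcal O/\mathfrak a^{j+1}$ for all $j\ge0$. Taking $j=\lfloor M/m\rfloor$, we deduce that
\begin{equation}\label{eq_jets}
V_{c+tM}\otimes\Omega\longrightarrow\mathcal O/\m^M\quad\text{is surjective for all }M\ge1.
\end{equation}

Suppose first that the characteristic is $p>0$, and let $q=p^e$. Define an additive map $T:R_\Omega\to R_\Omega$ by
\[
T(b\,x_1^{a_1}\cdots x_n^{a_n})=b^{1/q}\prod_ix_i^{(a_i+1)/q-1}\qquad(b\in\Omega)
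\]
if $q$ divides every $a_i+1$, and by $0$ otherwise. The map $F\,dx\mapsto T(F)\,dx$, where $dx=dx_1\wedge\dots\wedge dx_n$, is the $e$-th iterate of the Cartier operator on forms of top degree, and it does not depend on the coordinates (\cite[\S1.3]{BK05}). A polynomial change of coordinates multiplies $dx$ by a constant, so it multiplies $T$ by a non-zero constant. The formula gives $\deg T(F)\le\deg(F)/q$. The same therefore holds for each $\deg_h$, and
\[
\delta(T(F))\le\delta(F)/q.
\]
We use the operator $T$ attached to the coordinates $y_i=x_i-\xi_i$. By \eqref{eq_jets} with $M=(n+2)q$, there are polynomials $G_i$ such that
\[
G_i\equiv(y_1\cdots y_n)^{q-1}y_i^q\mod\m^{(n+2)q},\qquad\delta(G_i)\le c+(n+2)qt.
\]
A monomial in $y$ of degree at least $(n+2)q$ is sent by $T$ into $\m^2$. Hence $T(G_i)\equiv y_i$ modulo $\m^2$, and $\delta(T(G_i))\le(n+2)t+c/q$. Since the values of $\delta$ are discrete, $\delta(T(G_i))\le(n+2)t$ for large $q$. Together with the constants, these polynomials span $\mathcal O/\m^2$.

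Suppose now that the characteristic is zero. The last condition in \eqref{eq_hyp} means that $\m^l\subset\mathfrak a+\m^{l+1}$ for some $l$. Let $A\subset\Omega$ be a finitely generated ring over which $\xi$, the $F_i$, the automorphisms $h^{\pm1}$ for $h\in\Sigma$, and this inclusion are defined. Then \eqref{eq_hyp} holds modulo every maximal ideal of $A$. The space $V_{(n+2)t}\otimes\Omega$ is the kernel of a matrix $U$ with entries in $A$, and the map to $\mathcal O/\m^2$ is given by another such matrix $U'$. The desired surjectivity means that the rank of $(U,U')$ exceeds that of $U$ by $n+1$. After inverting an element of $A$, neither rank changes under reduction modulo a maximal ideal. The residue fields are finite, so we conclude by the first case.
\end{proof}

\subsection{Differentiation}

\begin{lem}\label{lem_derivative}
Let $P_1,\dots,P_n\in V_1$ have Jacobian $J\ne0$. There are linear maps $D_\alpha:R\to R$, indexed by $\alpha\in\mathbb N^n$, such that for every extension $\Omega$ of $k$, every $F\in R_\Omega$ and every $\zeta\in\A^n(\Omega)$:
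\begin{enumerate}
\item[(i)] $\delta(D_\alpha F)\le\delta(F)+2n|\alpha|$;
\item[(ii)] $\ord_\zeta D_\alpha F\ge\ord_\zeta F-|\alpha|$;
\item[(iii)] if $J(\zeta)\ne0$, then $\ord_\zeta F=\inf\{|\alpha|\mid D_\alpha F(\zeta)\neq0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z=(z_1,\dots,z_n)$ be new variables and write $P=(P_1,\dots,P_n)$. By the formal implicit function theorem, there is a unique homomorphism of $k$-algebras $\Phi:R\to\K[[z]]$ which is the identity modulo $z$ and satisfies $\Phi(P)=P+J^2z$. We define the $D_\alpha$ by $\Phi(F)=\sum_\alpha D_\alpha F\,z^\alpha$. A polynomial change of coordinates multiplies $J$ by a constant, and so it multiplies each $D_\alpha$ by a non-zero constant.

Let $P'$ be the Jacobian matrix. Taylor expansion gives
\[
P(x+Jw)=P(x)+JP'w+J^2Q(w),\qquad Q(w)=\sum_{|\beta|\ge2}J^{|\beta|-2}P_\beta(x)\,w^\beta,
\]
where the entries of $P_\beta$ have degree at most $d=\max_i\deg P_i$. The equation
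\[
w=\adj(P')\,(z-Q(w))
\]
has a solution $w\in R[[z]]^n$ without constant term, obtained by iteration from $w=0$. It satisfies $P(x+Jw)=P+J^2z$. Hence $\Phi(F)=F(x+y)$ with $y=Jw$, and $D_\alpha$ maps $R$ to $R$.

Give weight $1$ to each $x_i$ and weight $-2nd$ to each $z_i$. The entries of $\adj(P')$ have degree at most $(n-1)d$, and $\deg J\le nd$. If all monomials of $w$ have weight at most $-nd$, then those of $z-Q(w)$ have weight at most $d-2nd$, and those of $\adj(P')(z-Q(w))$ have weight at most $-nd$. So this bound holds for the solution, and all monomials of $y$ have weight at most $0$. It follows that
\[
\deg D_\alpha F\le\deg F+2nd|\alpha|.
\]
The same computation holds in the coordinates attached to any $h\in\Sigma$, where $d\le1/w_h$. This proves (i).

Since $y$ has no constant term in $z$, the operator $D_\alpha$ is an $R$-linear combination of Hasse derivatives of order at most $|\alpha|$, which gives (ii). Finally, the linear part of $y$ is $J\adj(P')z$. If $J(\zeta)\ne0$, then $z\mapsto\zeta+y(\zeta,z)$ is a formal system of coordinates at $\zeta$, whence (iii).
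\end{proof}

\subsection{Construction of fibrations}

\begin{prop}\label{prop_fibration}
Suppose that $V_1$ contains $n$ polynomials with non-zero Jacobian. Let $0<t\le1$ and $s=t^2/(8n)$. If $\dim Z_s(\xi)=\dim Z_t(\xi)<n$, then $\K_t\ne k$.
\end{prop}

\begin{proof}
Let $e$ be the common dimension, and let $Z$ be a component of $Z_t(\xi)$ of dimension $e$. It is also an irreducible component of the zero locus of $\F_s(\xi)$. Let $\zeta\in Z(\Omega')$ lie over the generic point of the scheme $Z$, where $\Omega'$ is a large algebraically closed extension of $\Omega$. As $Z$ contains $\xi$, the point $\zeta$ is a generic point of $\A^n$ in our sense. In particular $J(\zeta)\ne0$.

\medskip
\textbf{Step 1}: We show that $\F_s(\xi)\subset\F_t(\zeta)$.

Take $F\in\F_s(\xi)$ non-zero, and put $m=\ord_\xi F$. If $|\alpha|\le tm/(8n)$, Lemma \ref{lem_derivative} gives
\[
\ord_\xi D_\alpha F\ge m/2,\qquad\delta(D_\alpha F)\le sm+tm/4\le tm/2.
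\]
Thus $D_\alpha F\in\F_t(\xi)$, and $D_\alpha F$ vanishes at $\zeta$. By Lemma \ref{lem_derivative}.(iii), we get $\ord_\zeta F>tm/(8n)=sm/t$. Therefore $F(\zeta)=0$ and $\delta(F)\le sm\le t\ord_\zeta F$.

\medskip
\textbf{Step 2}: We show that $Z_t(\zeta)=Z_t(\xi)=Z$ over $\Omega'$.

The only component of the zero locus of $\F_s(\xi)$ which contains $\zeta$ is $Z$. By Step 1, we have $Z_t(\zeta)\subset Z$. Both have dimension $e$ and $Z$ is irreducible, so they are equal. In particular $Z_t(\zeta)$ is irreducible. The same then holds for $Z_t(\xi)$, which must be $Z$.

\medskip
\textbf{Step 3}: We find a non-constant element of $\K_t$.

Let $k_Z\subset\Omega$ be the smallest field containing $k$ over which the ideal of $Z$ is defined. By a theorem of Weil (\cite[III, \S2]{Lan58}), a $k$-automorphism of $\Omega$ or $\Omega'$ preserves $Z$ if and only if it fixes $k_Z$ pointwise. The variety $Z=Z_t(\xi)$ is preserved by $\Aut(\Omega/k(\xi))$, so $k_Z$ lies in the perfect closure of $k(\xi)$. We have $k_Z\ne k$, because $Z$ is a proper subvariety containing a generic point. Taking a power of an element of $k_Z\setminus k$ if necessary, we find $u\in\K\setminus k$ such that $u(\xi)\in k_Z$.

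Choose a $k$-automorphism $\sigma$ of $\Omega'$ with $\sigma(\xi)=\zeta$. Then $\sigma(Z)=Z_t(\zeta)=Z$ by Step 2, so that $u(\zeta)=\sigma(u(\xi))=u(\xi)$. This means that $u-u(\xi)$ vanishes on $Z$, that is, $u\in\K_t$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_D}}
We start with a formal remark, which will be used again in \S\ref{sec_surfaces}. In it, the dimension of a field means its transcendence degree over $k$.

\begin{lem}\label{lem_chain}
Let $(A_t)$ and $(A_t')$ be two increasing families of finite dimensional subspaces of a vector space, or of subfields of $\K$ which contain $k$ and are algebraically closed in $\K$. Suppose that $A_t\subset A'_{\rho t}$ and $A'_t\subset A_{\rho t}$ for all $t>0$. If $A_s=A_{\rho^2s}$ and $\dim A'_{s'}=\dim A_s$, then $A'_{s'}=A_s$.
\end{lem}

\begin{proof}
If $s'\ge\rho s$, then $A_s\subset A'_{s'}$. Otherwise $A'_{s'}\subset A_{\rho^2s}=A_s$. In both cases the equality of dimensions concludes.
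\end{proof}

We now fix the constants:
\[
\theta_0=\frac1{4(n+2)},\qquad\theta_{j+1}=\frac{\theta_j^2}{8n},\qquad N=\binom{n+2/\theta_n}{n},\qquad\rho=2^{1/(2N+1)}.
\]

\begin{defi}
A \emph{marker} of $\delta$ is either a fibration of the form $\K_s$ with $\K_s=\K_{\rho^2s}$, or a space $V_s$ with $V_s=V_{\rho^2s}$ which has dimension at most $N$ and contains $n$ algebraically independent polynomials.
\end{defi}

Properties (i) and (ii) of Theorem \ref{thm_D} are clear, and (iii) follows from \eqref{eq_interleave} and Lemma \ref{lem_chain}. It remains to prove that a marker exists.

The number $\tau=\inf\{t\mid\K_t=\K\}$ is finite and positive. Multiplying $\delta$ by a constant does not change its markers, so we may assume that $\tau=2\theta_0$. Then $(n+2)\cdot2\tau=1$. By Proposition \ref{prop_minkowski}, the space $V_1$ contains $n$ polynomials with non-zero Jacobian. In particular they are algebraically independent.

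Suppose first that $\F_{\theta_n}(\xi)\ne\{0\}$. The $n+1$ integers $\dim Z_{\theta_j}(\xi)$, for $0\le j\le n$, form a monotone sequence in $\{0,\dots,n-1\}$, so two consecutive ones are equal. Proposition \ref{prop_fibration} then gives $\K_{\theta_0}\ne k$. Hence $\K_t$ is a fibration for all $t\in[\theta_0,2\theta_0)$. This interval contains the $N+1$ points $\theta_0\rho^{2j}$ with $0\le j\le N$. As $N\ge n$, the field $\K_t$ is the same at two consecutive ones, and we have found a marker.

Suppose now that $\F_{\theta_n}(\xi)=\{0\}$. Then every non-zero $F\in V_2\otimes\Omega$ satisfies $\ord_\xi F<2/\theta_n$. So $V_2\otimes\Omega$ embeds in $R_\Omega/\m^{2/\theta_n}$, and $\dim V_2\le N$. Two consecutive spaces among the $V_{\rho^{2j}}$, for $0\le j\le N$, are therefore equal. They contain $V_1$, and this is again a marker. \qed

\section{Birational maps of surfaces}\label{sec_surfaces}

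\subsection{Nets and pencils of small degree}
In this subsection $n=2$. Let $\mathcal Z$ be the direct limit, under pullback, of the spaces $\NS(Y)_{\mathbb R}$, where $Y$ runs over the smooth projective models of $\K$ (see \cite{BFJ08,Can11}). Given a model $Y$, every class can be written as a finite sum
\[
M=M_Y-\sum_pa_pE_p,\qquad M_Y\in\NS(Y)_{\mathbb R},
\]
where $p$ ranges over the points of $Y$ and the infinitely near points, and $E_p$ is the total transform of the exceptional curve of $p$. We have $(M^2)=(M_Y^2)-\sum a_p^2$. If $M$ is nef, then $M_Y$ is nef, $a_p\ge0$, and $a_{p'}\le a_p$ when $p'$ is infinitely near to $p$. For a class $C$ defined on a model $Y$, the number $\kappa(C)=-(K_Y\cdot C)$ does not depend on $Y$.

Let $\mathcal N\subset\mathcal Z$ consist of the classes of lines on models isomorphic to $\Pg^2$, called \emph{nets}, and of the classes of fibres on models which are $\Pg^1$-bundles over $\Pg^1$, called \emph{pencils}. They are nef and integral, with $\kappa=3$ and $\kappa=2$ respectively. The set $\mathcal N$ is invariant under the Cremona group. The stabilizer of a net is $\PGL_3(k)$, and that of a pencil is an extension of $\PGL_2(k)$ by $\PGL_2(k(x))$. Both are exact.

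Let $M$ be a rational nef class with $(M^2)>0$. The ratios $(M\cdot C)/\kappa(C)$, for $C\in\mathcal N$, are positive and have bounded denominators. So they have a minimum $m(M)>0$. We denote by $W_t(M)$ the subspace of $\mathcal Z$ spanned by the classes $C\in\mathcal N$ with $(M\cdot C)\le t\kappa(C)$. The next lemma is a variant of the Noether--Fano argument (see \cite{Cor95}).

\begin{lem}\label{lem_rank}
For $m(M)\le t\le1.01\,m(M)$, we have $1\le\dim W_t(M)\le11$.
\end{lem}

\begin{proof}
We normalize $m(M)=1$. Suppose first that the minimum is attained by a net $H$, on a model $Y\simeq\Pg^2$. Then $K_Y+M_Y=0$ and $(M_Y^2)=9$. For $p\in Y$ the class $H-E_p$ is a pencil, so $3-a_p\ge2$. Hence all $a_p$ are at most $1$.

Otherwise the minimum is attained by a pencil $F$, and $(M\cdot F)=2$. Among the $\Pg^1$-bundles $Y$ with fibre class $F$, choose one for which $(M_Y^2)$ is minimal. This is possible since these positive numbers have bounded denominators. The elementary transformation at $p\in Y$ changes $(M_Y^2)$ by $(2-a_p)^2-a_p^2$, so again all $a_p$ are at most $1$. We can write $K_Y+M_Y=bF$, and then $(M_Y^2)=8+4b$.

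We claim that $b\ge0$. Let $\sigma$ be a section of $Y$ with $(\sigma^2)=-e\le0$. Then $(M\cdot\sigma)=2-e+b\ge0$, so $b<0$ would force $e\le1$. If $e=0$, the pencil $\sigma$ would satisfy $(M\cdot\sigma)=2+b<2$. If $e=1$, the net $\sigma+F$ would satisfy $(M\cdot(\sigma+F))=3+b<3$. Both contradict $m(M)=1$.

Now let $C=C_Y-\sum m_pE_p$ be an element of $\mathcal N$ with $(M\cdot C)\le1.01\,\kappa(C)$. The $m_p$ are non-negative integers, and in both cases
\begin{equation}\label{eq_noether}
((K_Y+M_Y)\cdot C)+\sum_p(1-a_p)m_p=(M\cdot C)-\kappa(C)\le0.03,
\end{equation}
where all terms on the left are non-negative. In the second case, if $F$ is the only such class, the lemma is proved. If there is another one, it satisfies $(F\cdot C)\ge1$ by the Hodge index theorem, so $b\le0.03$.

We may thus assume in both cases that $\sum a_p^2<(M_Y^2)\le9$. Then at most nine points satisfy $a_p\ge0.97$, and \eqref{eq_noether} shows that $m_p=0$ at all other points. So all our classes $C$ lie in the span of $\NS(Y)$ and of at most nine classes $E_p$.
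\end{proof}

\subsection{Exactness}

\begin{prop}\label{prop_cremona}
The plane Cremona group $\Gamma=\Aut(k(x_1,x_2)/k)$ is exact.
\end{prop}

\begin{proof}
Put $\rho_1=1.01^{1/22}$. Let $M$ be a rational nef class with $(M^2)>0$. By Lemma \ref{lem_rank}, there is an $s$ such that $W_s(M)=W_{\rho_1^2s}(M)$ has dimension between $1$ and $11$. We call such a space a marker of $M$. Its stabilizer in $\Gamma$ is exact, since it acts linearly on the marker and the kernel of this action fixes an element of $\mathcal N$.

Choose a rational number $\eta>1$ such that $\eta(\eta+\sqrt{\eta^2-1})\le\rho_1$. Let $S\subset\Gamma$ be finite and symmetric, and let $c_0$ and $\varphi$ be as in \S\ref{sec_degrees}. Choose $\ell$ such that $2\varphi(j)\le\eta^j$ for all $j\ge\ell$. For $g,h$ in the same piece $\Lambda$, put
\[
L_{g,h}=\eta^{-\dist_\Lambda(g,h)}L_h.
\]
Let $\Pi_g$ be the convex hull of the classes $L_{g,h}$ with $\dist_\Lambda(g,h)\le\ell$. There are only finitely many polytopes $g^{-1}\Pi_g$. In each of them we choose a rational point at which the self-intersection is maximal, and a marker of this point. Such a point exists because the critical points of a rational quadratic form on a rational affine space form a rational affine subspace, on which the form is constant. Translating by $g$, we obtain a nef class $M_g\in\Pi_g$ with $(M_g^2)\ge1$, and a marker $O(g)$ of $M_g$.

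By maximality, $(L_{g,h}\cdot M_g)\le(M_g^2)$ when $\dist_\Lambda(g,h)\le\ell$. This remains true for all other $h\in\Lambda$, since Proposition \ref{prop_subexp} and Siu's inequality then give $L_{g,h}\le L_g$. If $g,g'$ are adjacent in $\Lambda$, the classes $M=M_g$ and $M'=M_{g'}$ therefore satisfy
\[
(M\cdot M')\le\eta\min\big((M^2),(M'^2)\big).
\]
By the Hodge index theorem we can write $(M\cdot M')=\sqrt{(M^2)(M'^2)}\cosh d$ with $d\ge0$. Then $\cosh d\le\eta$ and $\sqrt{(M'^2)/(M^2)}\le\eta$. The class $e^dM/\sqrt{(M^2)}-M'/\sqrt{(M'^2)}$ is isotropic and meets $M$ non-negatively, so it meets every nef class non-negatively. It follows that $(M'\cdot C)\le\rho_1(M\cdot C)$ for all $C\in\mathcal N$, and symmetrically.

By Lemma \ref{lem_chain}, we get $O(g)=O(g')$ as soon as these two spaces have the same dimension. Proposition \ref{prop_criterion} now applies to the colouring $c(g)=(c_0(g),\dim O(g))$, with $D=22$.
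\end{proof}

\begin{cor}\label{cor_surface}
Let $E/E_0$ be a finitely generated field extension of transcendence degree one or two, with $E_0$ algebraically closed in $E$. Then $\Aut(E/E_0)$ is exact.
\end{cor}

\begin{proof}
The ring $E\otimes_{E_0}\overline{E_0}$ has a unique prime ideal. Its residue field contains $E$, so $\Aut(E/E_0)$ acts faithfully on it. We may therefore assume that $E_0$ is algebraically closed, and that $E$ is the function field of a smooth projective curve or surface $X$.

Rational surfaces are covered by Proposition \ref{prop_cremona}. If $X$ is birationally ruled over a curve $X_0$ of positive genus, the ruling is invariant, and the group is an extension of a subgroup of $\Aut(X_0)$ by $\PGL_2(E_0(X_0))$. It remains to treat curves and minimal non-ruled surfaces, for which the group is $\Aut(X)$. The kernel of its linear action on $\NS(X)_{\mathbb Q}$ is the group of points of an algebraic group of finite type (see \cite{Bri19}). By Chevalley's structure theorem, this kernel is built by extensions from a linear group, an abelian group and a finite group. So it is exact.
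\end{proof}

\section{Application to groups of polynomial automorphisms}\label{sec_applications}

From now on $\rho$ and $N$ are the constants of Theorem \ref{thm_D}. Expressing the coordinates $gx_i$ in terms of the $hx_j$, we see that
\begin{equation}\label{eq_compare}
\deg_h\le\deg(h^{-1}g)\cdot\deg_g\qquad(g,h\in\Aut(\A^n_k)).
\end{equation}

\subsection{Proof of Theorem \ref{thm_B}}
The condition is clearly necessary. Conversely, suppose that the stabilizers of fibrations in $\Gamma$ are exact. Let $V\subset R$ be a finite dimensional subspace containing $n$ algebraically independent polynomials. The extension $\K/k(V)$ is finite, so the stabilizer of $V$ acts linearly on $V$ with finite kernel. Thus $\Gamma$ acts with exact stabilizers on the set of all markers of all gauges.

Let $S\subset\Gamma$ be finite and symmetric, and let $c_0$ and $\varphi$ be as in \S\ref{sec_degrees}. For $g$ in a piece $\Lambda$, define
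\[
\delta_g=\sup_{h\in\Lambda}\ \rho^{-\dist_\Lambda(g,h)}\deg_h.
\]
Choose $\ell$ such that $\varphi(j)\le\rho^j$ for all $j\ge\ell$. By Proposition \ref{prop_subexp} we have $\deg(h^{-1}g)=(L_g\cdot L_h^{n-1})\le\varphi(\dist_\Lambda(g,h))$. So \eqref{eq_compare} shows that the terms with $\dist_\Lambda(g,h)\ge\ell$ are bounded by the term $h=g$. Therefore $\delta_g$ is a gauge.

Moreover $g^{-1}\delta_g$ is a maximum of functions $\rho^{-j}\deg_f$ with $f\in S^\ell$ and $0\le j\le\ell$, so it takes finitely many values as $g$ varies. Choose a marker for each of these values, and translate it by $g$ to get a marker $O(g)$ of $\delta_g$. The set of the $g^{-1}O(g)$ is then finite.

Let $c(g)$ be the pair formed by $c_0(g)$ and the colour of $O(g)$. It takes at most $D=2^{n-1}(N+n)$ values, and $D$ does not depend on $S$. Suppose that $c(gs)=c(g)$ with $s\in S$. Then $g$ and $gs$ lie in the same piece, at distance at most $1$. By the triangle inequality $\delta_g$ and $\delta_{gs}$ are $\rho$-close, and Theorem \ref{thm_D}.(iii) gives $O(gs)=O(g)$. By Proposition \ref{prop_criterion}, the group $\Gamma$ is exact. \qed

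\subsection{Proof of Theorem \ref{thm_A}}
Let $n=3$ and let $\K'$ be a fibration. Its stabilizer is an extension of a subgroup of $\Aut(\K'/k)$ by a subgroup of $\Aut(\K/\K')$. Both field extensions are finitely generated of transcendence degree one or two, so the stabilizer is exact by Corollary \ref{cor_surface}. We conclude by Theorem \ref{thm_B}. \qed

\subsection{Proof of Theorem \ref{thm_C}}
Let $\Gamma$ be the group generated by $S$, with word length $|\cdot|$, and set
\[
\delta=\sup_{h\in\Gamma}\ \rho^{-|h|}\deg_h.
\]
Since $\lambda(S)<\rho$, we have $\deg(h^{-1})\le\rho^{|h|}$ for all but finitely many $h$. By \eqref{eq_compare}, $\delta$ is a gauge. Let $O$ be one of its markers. For $s\in S$, the gauge $s\delta=\sup_h\rho^{-|h|}\deg_{sh}$ is $\rho$-close to $\delta$, and $sO$ is a marker of $s\delta$ with the same colour as $O$. Hence $sO=O$, and $\Gamma$ preserves $O$.

If $O$ is a fibration, we are done. Otherwise $O$ is a finite dimensional space $V$, and each coordinate satisfies an equation
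\[
a_mx_i^m+\dots+a_1x_i+a_0=0,\qquad a_j\in k[V],\quad a_m\ne0,\quad m\ge1.
\]
As $V$ is invariant, there is an integer $b$ such that $\deg(ga_j)\le b$ for all $j$ and all $g\in\Gamma$. Apply $g$ to the equation. If we had $\deg(gx_i)>b$, the first term would have larger degree than all the others, which is impossible. So $\Gamma$ has bounded degree.

For the last assertion, take $S=\{1,f,f^{-1}\}$. By log-concavity, $\deg(f^{-m})=d_{n-1}(f^m)\le\deg(f^m)^{n-1}$. Hence $\lambda(S)=1$, and the first assertion applies. \qed

\begin{thebibliography}{GHW05}

\bibitem[BP07]{BP07} L.~Barreira and Ya.~Pesin, \emph{Nonuniform hyperbolicity}, Cambridge University Press, 2007.

\bibitem[BGH22]{BGH22} M.~Bestvina, V.~Guirardel and C.~Horbez, \emph{Boundary amenability of $\mathrm{Out}(F_N)$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022).

\bibitem[BFJ08]{BFJ08} S.~Boucksom, C.~Favre and M.~Jonsson, \emph{Degree growth of meromorphic surface maps}, Duke Math. J. \textbf{141} (2008).

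\bibitem[Bri19]{Bri19} M.~Brion, \emph{Notes on automorphism groups of projective varieties}, lecture notes, Institut Fourier.

\bibitem[BK05]{BK05} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.

\bibitem[Can01]{Can01} S.~Cantat, \emph{Dynamique des automorphismes des surfaces K3}, Acta Math. \textbf{187} (2001).

\bibitem[Can11]{Can11} S.~Cantat, \emph{Sur les groupes de transformations birationnelles des surfaces}, Ann. of Math. \textbf{174} (2011).

\bibitem[CK23]{CK23} P.-E.~Caprace and M.~Kassabov, \emph{Tame automorphism groups with property (T) and alternating quotients}, Trans. Amer. Math. Soc. \textbf{376} (2023).

\bibitem[Cor95]{Cor95} A.~Corti, \emph{Factoring birational maps of threefolds after Sarkisov}, J. Algebraic Geom. \textbf{4} (1995).

\bibitem[Cut15]{Cut15} S.~D.~Cutkosky, \emph{Teissier's problem on inequalities of nef divisors}, J. Algebra Appl. \textbf{14} (2015).

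\bibitem[DG07]{DG07} M.~Dadarlat and E.~Guentner, \emph{Uniform embeddability of relatively hyperbolic groups}, J. Reine Angew. Math. \textbf{612} (2007).

\bibitem[Dan20]{Dan20} N.-B.~Dang, \emph{Degrees of iterates of rational maps on normal projective varieties}, Proc. Lond. Math. Soc. \textbf{121} (2020).

\bibitem[DF01]{DF01} J.~Diller and C.~Favre, \emph{Dynamics of bimeromorphic maps of surfaces}, Amer. J. Math. \textbf{123} (2001).

\bibitem[EKL95]{EKL95} L.~Ein, O.~K\"uchle and R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995).

\bibitem[Fio25]{Fio25} E.~Fioravanti, \emph{Growth of automorphisms of virtually special groups}, arXiv:2501.12321.

\bibitem[FM89]{FM89} S.~Friedland and J.~Milnor, \emph{Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems \textbf{9} (1989).

\bibitem[Giz80]{Giz80} M.~H.~Gizatullin, \emph{Rational $G$-surfaces}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{44} (1980).

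\bibitem[GHW05]{GHW05} E.~Guentner, N.~Higson and S.~Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{101} (2005).

\bibitem[Ham09]{Ham09} U.~Hamenst\"adt, \emph{Geometry of the mapping class groups I: boundary amenability}, Invent. Math. \textbf{175} (2009).

\bibitem[Hig00]{Hig00} N.~Higson, \emph{Bivariant $K$-theory and the Novikov conjecture}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem[HR00]{HR00} N.~Higson and J.~Roe, \emph{Amenable group actions and the Novikov conjecture}, J. Reine Angew. Math. \textbf{519} (2000).

\bibitem[HK03]{HK03} J.-M.~Hwang and J.~Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. \textbf{325} (2003).

\bibitem[Kid08]{Kid08} Y.~Kida, \emph{The mapping class group from the viewpoint of measure equivalence theory}, Mem. Amer. Math. Soc. \textbf{196} (2008).

\bibitem[KW99]{KW99} E.~Kirchberg and S.~Wassermann, \emph{Permanence properties of $C^*$-exact groups}, Doc. Math. \textbf{4} (1999).

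\bibitem[LP21]{LP21} S.~Lamy and P.~Przytycki, \emph{Presqu'un immeuble pour le groupe des automorphismes mod\'er\'es}, Ann. H. Lebesgue \textbf{4} (2021).

\bibitem[Lan58]{Lan58} S.~Lang, \emph{Introduction to algebraic geometry}, Interscience, 1958.

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[MS14]{MS14} M.~Musta\c{t}\u{a} and K.~Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. \textbf{358} (2014).

\bibitem[Oza00]{Oza00} N.~Ozawa, \emph{Amenable actions and exactness for discrete groups}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{330} (2000).

\bibitem[SU04]{SU04} I.~Shestakov and U.~Umirbaev, \emph{The tame and the wild automorphisms of polynomial rings in three variables}, J. Amer. Math. Soc. \textbf{17} (2004).

\bibitem[Yu00]{Yu00} G.~Yu, \emph{The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. \textbf{139} (2000).

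\end{thebibliography}

\end{document}
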